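# Convexity and the fundamental gap for interacting particles on graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jarret and Jordan proved fundamental gap theorems for two families of discrete Schrödinger operators with convex potentials. Both families reduce to tridiagonal matrices. We prove inverse-polynomial gap bounds for many-body operators acting on spaces of exponential dimension.

- The repulsive Bose–Hubbard model on a torus has an inverse-polynomial gap in every dimension and at every filling, uniformly in the interaction strength.
- On any connected graph, any convex on-site interaction has an inverse-polynomial gap with high probability after a weak random field is added.
- The Heisenberg antiferromagnet on an even torus of side $L$ in dimension $d\ge3$ has spectral gap of order exactly $L^{-d}$.

The proofs rest on an eigenvalue inequality for operators that preserve Lorentzian polynomials.

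## 1. Introduction

Jarret and Jordan [JJ1] proved that the hypercube Laplacian plus a convex function of the Hamming weight has gap at least 2 on symmetric functions. Their broader aim was to find general gap bounds for adiabatic computation and condensed matter physics.

Their hypercube operator describes $N$ bosons on a graph with two vertices, with a potential that is convex in the occupation numbers. We replace the two vertices by a graph with $m$ vertices. The dimension becomes $\binom{N+m-1}{N}$, and the operator can undergo quantum phase transitions. We ask whether convexity still gives a gap of size $1/\mathrm{poly}(m,N)$.

### 1.1 Setting

Let $V$ be a set of $m\ge2$ sites. Let $t_{xy}=t_{yx}\ge0$, with $t_{xx}=0$, and assume that the graph of pairs with $t_{xy}>0$ is connected. Sums over pairs or edges are unordered. Let each $W_x$ be a finite-valued convex sequence:
$$W_x(k+1)+W_x(k-1)\ge 2W_x(k).$$
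A **convex Hamiltonian** is an operator of either of the following types.

**Bosons.** With bosonic annihilation operators $a_x$ and $n_x=a_x^*a_x$,
$$H=-\sum_{\{x,y\}}t_{xy}(a_x^*a_y+a_y^*a_x)+\sum_xW_x(n_x).\tag{B}$$

**Spins.** With spin $\kappa_x/2$ at $x$, $n_x=S_x^3+\kappa_x/2$, and $|J_{xy}|\le2t_{xy}$,
$$H=-\sum_{\{x,y\}}t_{xy}(S_x^+S_y^-+S_y^+S_x^-)+\sum_{\{x,y\}}J_{xy}n_xn_y+\sum_xW_x(n_x).\tag{S}$$

Both classes are closed under adding arbitrary real fields $\sum_x v_xn_x$, and both conserve $\hat N=\sum_xn_x$.

Let $E_k$ be the lowest eigenvalue in the sector $\hat N=k$. It is simple by the Perron–Frobenius theorem. Throughout, $N\ge1$, and for spins $N<\sum_x\kappa_x$. The **fundamental gap** $\Gamma_N$ is the difference between the two lowest eigenvalues in sector $N$. The **charge gap** is
$$\Delta_N=E_{N+1}+E_{N-1}-2E_N.$$

### 1.2 Main results

**Theorem 1 (Bose–Hubbard model).** Let $G$ be a Cartesian product of cycles and complete graphs, for example the torus $(\mathbb Z/L)^d$. Let $m$ be its number of vertices and $D$ its diameter. For all $t>0$, $U\ge0$ and $N\ge1$, the operator
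$$H=-t\sum_{x\sim y}(a_x^*a_y+a_y^*a_x)+\frac U2\sum_xn_x(n_x-1)\tag{1}$$
satisfies
$$\boxed{\ \Gamma_N\ge\frac{t}{2304\,m^2D^2N^3}\ }$$
The same bound holds for hard-core bosons ($U=\infty$, $N<m$), that is, for the spin-½ XY model.

In particular, the bound holds throughout the superfluid–Mott transition.

No such bound can hold for all convex Hamiltonians, since one particle in a double well already has an exponentially small gap. The next theorem shows that such examples are unstable.

**Theorem 2 (all graphs, all convex potentials).** Let $H$ be any convex Hamiltonian. Let $v_x$ be independent real random variables with densities bounded by $1/\delta$, for example uniform on $[0,\delta]$. For every $\eta>0$, the gap of $H+\sum_xv_xn_x$ satisfies
$$\mathbb P(\Gamma_N<\eta)\le6912\,m^3N^3\,\frac{\eta}{\delta}.$$

**Theorem 3 (Heisenberg antiferromagnet).**

(a) Let $H=\sum_{x\sim y}j_{xy}\,\mathbf S_x\cdot\mathbf S_y$, with $j_{xy}>0$, on a connected bipartite graph whose two parts have the same sum of spin magnitudes. Then the first excited level of $H$ contains a triplet.

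(b) Take $j_{xy}=1$ and spin $S$ on $(\mathbb Z/L)^d$, with $L\ge4$ even. The spectral gap on the full Hilbert space is at least $2dL^{-d}$. If $d\ge3$, or if $d=2$ and $S\ge1$, it is $\Theta(L^{-d})$.

The constant 2 of Jarret and Jordan also has a counterpart with arbitrarily many variables. Partition $M$ bits into $m$ blocks of sizes $\kappa_x$. Let $\mathcal L$ be the Laplacian of the Johnson graph, whose vertices are the strings of weight $N$ and whose edges join strings at Hamming distance 2. The functions that are symmetric within each block form sector $N$ of the spin space, with $n_x$ the Hamming weight of block $x$.

**Theorem 4 (sharp bound).** On this space, $\mathcal L+\sum_xW_x(n_x)$ has gap at least 2 for all convex $W_x$. More generally, so does $\mathcal L+H$ for every $H$ of the form (S). The constant is optimal.

These results follow from two structural theorems.

**Theorem 5 (comparison).** Every convex Hamiltonian satisfies $0\le\Delta_N\le2\Gamma_N$.

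Let $\rho_k(x)$ be the expectation of $n_x$ in the ground state of sector $k$. Call that sector **$\chi$-stiff** if
$$E_k(H+sn_x)\ge E_k(H)+s\rho_k(x)-\tfrac12\chi s^2\qquad\text{for all }x\in V,\ s\in\mathbb R.\tag{2}$$
Thus $\chi$ bounds the response of the local density to a local field.

**Theorem 6 (gap criterion).** If sectors $N-1,N,N+1$ of a convex Hamiltonian are $\chi$-stiff, then
$$\Gamma_N\ge\frac1{1152\,\chi\, m^2N^2}.$$

For general Hamiltonians, nearly degenerate states can be invisible to all local observables. Theorem 6 shows that convexity rules this out: a very small gap forces a very large response at a single site.

### 1.3 Previous results and credit

I had no access to the literature while writing. The following account is from memory, and Theorems 1–6 are new to the best of my knowledge.

- **Fundamental gap theorems.** Andrews and Clutterbuck [AC] settled the continuum conjecture. Their theorem does not cover graphs or contact repulsion. After [JJ1], Jarret and Jordan gave bounds for other graphs in terms of the number of vertices, or of shape properties of the ground state [JJ2, JJ3].
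- **Bosons.** Gap bounds are known in solvable cases, at strong coupling in the Mott phase [FFU], and in scaling limits governed by Bogoliubov theory [BBCS]. I know of no earlier inverse-polynomial bound for (1) at all couplings and fillings.
- **Heisenberg models.** The gap of the ferromagnet is known on every graph [CLR]. For the antiferromagnet, Lieb and Mattis [LM] ordered the lowest energies of each total spin. Gaussian domination [DLS, KLS] bounds the triplet energy from below, and Néel order gives an $O(L^{-d})$ upper bound on the gap [HL]. These results do not exclude much lower excited singlets. Theorem 3 does.
- **Lee–Yang methods.** I recall recent preprints of Wong–Bravyi–Gosset–Liu and Rayudu–Takahashi on Lee–Yang Hamiltonians. The gap bounds I know from that line of work require a symmetry-breaking field and vanish with it. Theorems 1 and 3 need no field.

Lorentzian polynomials are due to Brändén and Huh [BH], with equivalent notions developed by Gurvits and by Anari, Liu, Oveis Gharan and Vinzant. Propagating a property of polynomials through a Trotter product goes back to Asano and Suzuki–Fisher; see also [BBL]. The even and odd variables in Section 5 are in the tradition of Ginibre and of Messager–Miracle-Solé.

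## 2. Convex Hamiltonians preserve Lorentzian polynomials

Lorentzian polynomials form a class of homogeneous polynomials with nonnegative coefficients. We use only the following properties, proved in [BH, §2 and §3.1].

- **(L1)** For a fixed degree and set of variables, the class is closed under limits. It contains all linear forms with nonnegative coefficients. A quadratic form with nonnegative coefficients is Lorentzian if and only if its Hessian has at most one positive eigenvalue.
- **(L2)** The class is closed under products, partial derivatives, and substitution of nonnegative linear forms for the variables.
- **(L3)** If $(\lambda_k)$ is positive and log-concave, then $\sum_{k=0}^\kappa\binom\kappa k\lambda_kz^ku^{\kappa-k}$ is Lorentzian.
- **(L4)** Polarization preserves the class. For a variable $z$ of degree at most $\kappa$, polarization replaces $z^k$ by $e_k(z_1,\dots,z_\kappa)/\binom\kappa k$, where $e_k$ is the elementary symmetric polynomial.
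- **(L5)** Let $T$ be a degree-preserving linear map on polynomials of multidegree at most $\kappa$. If its symbol $\sum_{\alpha\le\kappa}\binom\kappa\alpha T(z^\alpha)u^{\kappa-\alpha}$ is Lorentzian, then $T$ preserves Lorentzian polynomials.

We represent states as polynomials in $(z_x)_{x\in V}$. Identify the occupation basis vector $|\alpha\rangle$ with $z^\alpha/\sqrt{\alpha!}$ for bosons, and with $\binom\kappa\alpha^{1/2}z^\alpha$ for spins. Then
$$a_x=\partial_x,\quad a_x^*=z_x,\qquad S_x^-=\partial_x,\quad S_x^+=\kappa_xz_x-z_x^2\partial_x,\qquad n_x=z_x\partial_x.$$
Sector $k$ consists of the homogeneous polynomials of degree $k$. For spins, the degree in $z_x$ is at most $\kappa_x$.

Call a degree-preserving linear map $T$ a **gate** if $T\otimes\mathrm{id}$ preserves Lorentzian polynomials in $z$ and any finite set of auxiliary variables. Products of gates are gates, as are sectorwise limits of gates. A map with Lorentzian symbol is a gate, by (L2) and (L5), because adding a variable $w$ on which it acts trivially multiplies the symbol by a power of $w+u$.

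**Lemma 7.**

(a) If $\lambda$ is a positive log-concave sequence, then $\lambda(n_x)$ is a gate.

(b) If $H$ is a convex Hamiltonian and $\tau>0$, then $e^{-\tau H}$ is a gate. In each sector, its matrix in the monomial basis has strictly positive entries.

*Proof.* For any bound on the degree in $z_x$, the one-variable symbol of $\lambda(n_x)$ is the polynomial in (L3). This proves (a). In particular, $e^{-\tau W_x(n_x)}$ is a gate.

By the Lie–Trotter formula, it suffices to treat the remaining terms of $H$ separately. For bosons, the hopping term generates the substitution $p(z)\mapsto p(e^{\tau\mathbf t}z)$, where $\mathbf t=(t_{xy})$. This is a gate by (L2).

For two spins ½, let $h=-t(S_1^+S_2^-+S_2^+S_1^-)+Jn_1n_2$. Put $C=\cosh\tau t$, $S=\sinh\tau t$ and $c=e^{-\tau J/2}$. The symbol of $e^{-\tau h}$ is
$$c^2z_1z_2+u_1u_2+C(z_1u_2+z_2u_1)+S(z_1u_1+z_2u_2).$$
Rescale $z\mapsto c^{-1/2}z$ and $u\mapsto c^{1/2}u$. The Hessian then has eigenvalues
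$$c+C+S,\qquad c-C-S,\qquad C-S-c,\qquad S-C-c.$$
The last three are nonpositive when $e^{-\tau t}\le c\le e^{\tau t}$, which is the condition $|J|\le2t$. Hence $e^{-\tau h}$ is a gate.

For general spins, polarize $z_x$ and $z_y$. Polarization intertwines $S_x^\pm$ and $n_x$ with the sums of the corresponding operators on $\kappa_x$ spins ½. The pair term therefore becomes a sum of $\kappa_x\kappa_y$ copies of $h$, whose exponential is a gate by Lie–Trotter. Setting the copies of each variable equal undoes the polarization. By (L2) and (L4), the pair term generates gates.

Finally, $H$ has nonpositive off-diagonal entries, and it is irreducible in each sector because the hopping graph is connected. Thus $e^{-\tau H}$ has strictly positive entries. ∎

## 3. The eigenvalue inequality

**Proposition 8.** Let $T$ be a gate whose matrices $T_k$ in sectors $k=N-1,N,N+1$ have strictly positive entries. Let $r_k$ be their Perron eigenvalues, and let $r_N'$ be the second largest modulus of an eigenvalue of $T_N$. Then
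$$(r_N')^2\le r_{N-1}r_{N+1}\le r_N^2.\tag{3}$$

*Proof.* For occupation vectors $\alpha,\beta$ with the same total $k\in\{N-1,N,N+1\}$, define the number
$$K_\ell(\beta,\alpha)=\partial^\beta(T^\ell z^\alpha).$$
It equals $\beta!$ times the $(\beta,\alpha)$ entry of $T_k^\ell$. By Perron–Frobenius,
$$r_k^{-\ell}K_\ell(\beta,\alpha)\ \text{ has a finite positive limit as }\ell\to\infty.\tag{4}$$
All implied constants below are independent of $\ell$.

*Step 1: a triangle inequality.* Write $\alpha+i$ for $\alpha$ with one particle added at site $i$. Call two configurations in sector $N$ *adjacent* if they have the form $\alpha+i$ and $\alpha+j$ with $i\ne j$. In that case $\alpha$ and $\alpha+i+j$ are also allowed configurations.

Take adjacent pairs $\alpha+i,\alpha+j$ and $\beta+p,\beta+q$. The polynomial
$$z^\alpha(z_i+w_2)(z_j+w_1)=z^{\alpha+i+j}+w_1z^{\alpha+i}+w_2z^{\alpha+j}+w_1w_2z^\alpha$$
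is Lorentzian. Applying $T^\ell$ and then $\partial^\beta$, both in the $z$ variables, gives a Lorentzian quadratic form.

Restrict its Hessian to the variables $z_p,z_q,w_1,w_2$, and replace the nonnegative diagonal by zero. Neither operation increases the number of positive eigenvalues. The resulting $4\times4$ matrix $Q$ is nonzero and has trace zero. It therefore has one positive and three nonpositive eigenvalues, so $\det Q\le0$.

The three products of complementary off-diagonal entries of $Q$ are
$$\begin{aligned}
A^2&=K_\ell(\beta+p,\alpha+i)\,K_\ell(\beta+q,\alpha+j),\\
B^2&=K_\ell(\beta+q,\alpha+i)\,K_\ell(\beta+p,\alpha+j),\\
C^2&=K_\ell(\beta+p+q,\alpha+i+j)\,K_\ell(\beta,\alpha),
\end{aligned}$$
where we take $A,B,C>0$. Expanding the determinant gives
$$\det Q=\big(C^2-(A+B)^2\big)\big(C^2-(A-B)^2\big).$$
Hence
$$|A-B|\le C\le A+B.\tag{5}$$

*Step 2: the right inequality in (3).* Put $\vartheta=\sqrt{r_{N-1}r_{N+1}}/r_N$. By (4), $A$ and $B$ have exact order $r_N^\ell$, while $C$ has exact order $(\vartheta r_N)^\ell$. Thus $C\le A+B$ forces $\vartheta\le1$.

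*Step 3: the left inequality in (3).* For configurations $\mu,\mu',\nu,\nu'$ in sector $N$, set
$$R_\ell(\nu,\nu';\mu,\mu')=\log\frac{K_\ell(\nu,\mu)K_\ell(\nu',\mu')}{K_\ell(\nu',\mu)K_\ell(\nu,\mu')}.$$
If both pairs are adjacent, then (5) gives
$$|R_\ell|=2|\log(A/B)|\le \frac{2C}{\min(A,B)}=O(\vartheta^\ell).$$
Any two configurations are joined by a chain of adjacent ones, and $R_\ell$ telescopes along chains in each pair of arguments. So $R_\ell=O(\vartheta^\ell)$ for all quadruples.

Together with (4), this shows that every $2\times2$ minor of $T_N^\ell$ is $O(r_N^{2\ell}\vartheta^\ell)$. These minors are the entries of $(\Lambda^2T_N)^\ell$, and the spectral radius of $\Lambda^2T_N$ is $r_Nr_N'$. Therefore $r_Nr_N'\le r_N^2\vartheta$, as required. ∎

**Proof of Theorem 5.** Apply (3) to $T=e^{-H}$, for which $r_k=e^{-E_k}$ and $r_N'=e^{-E_N-\Gamma_N}$. ∎

## 4. Proof of the gap criterion

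Theorem 5 alone does not suffice, because the charge gap can vanish, as it does for free bosons. The idea is to create a charge gap artificially by inserting a gate that is affine in one occupation number. Stiffness makes this gate nearly scalar on the low-energy part of each sector. If $\Gamma_N$ is very small, the three scalars are nearly in arithmetic progression. They are then strictly log-concave, which contradicts the left inequality in (3).

For a unit vector $u$ in sector $k$, write $\epsilon(u)=\langle u,(H-E_k)u\rangle$. Condition (2) says that
$$\epsilon(u)+s\big(\langle u,n_xu\rangle-\rho_k(x)\big)+\tfrac12\chi s^2\ge0$$
for all $u$, $x$ and $s$. It is therefore equivalent to
$$|\langle u,n_xu\rangle-\rho_k(x)|^2\le2\chi\,\epsilon(u)\qquad\text{for all }u,x.\tag{6}$$

**Proof of Theorem 6.** Put
$$\Gamma=\Gamma_N>0,\qquad \xi=\frac{2\chi m^2}{N^2},\qquad\sigma=\sqrt{\xi\Gamma}.$$
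The claim is equivalent to $\sigma\ge1/(24N^2)$, so we may assume $\sigma<1$.

*Step 1: choice of a site.* For every $k$,
$$\sum_x\Big(1+\frac mN\rho_k(x)\Big)=\frac mN(N+k).$$
Hence there is a site $o$ for which the numbers $q_k=1+\frac mN\rho_k(o)\ge1$ satisfy
$$\frac{q_{N+1}}{q_{N-1}}\ge\frac{2N+1}{2N-1}.$$
It follows that
$$q_{N+1}q_{N-1}\le\Big(1-\frac1{4N^2}\Big)\Big(\frac{q_{N+1}+q_{N-1}}2\Big)^2.\tag{7}$$

*Step 2: the $q_k$ are nearly in arithmetic progression.* Let
$$b=\rho_{N+1}(o)+\rho_{N-1}(o)-2\rho_N(o).$$
For every real $s$, the operator $H+sn_o$ is a convex Hamiltonian, so its charge gap is nonnegative. Bound its energies in sectors $N\pm1$ from above, using the ground states of $H$ as trial states. Bound its energy in sector $N$ from below by (2). This gives
$$0\le\Delta_N+sb+\chi s^2\qquad\text{for all }s\in\mathbb R.$$
Thus $b^2\le4\chi\Delta_N\le8\chi\Gamma$ by Theorem 5. Equivalently, $\frac mN|b|\le2\sigma$, so
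$$\frac{q_{N+1}+q_{N-1}}2\le q_N+\sigma\le q_N(1+\sigma).\tag{8}$$

*Step 3: the inserted gate.* For $\tau>0$, define
$$g=1+\frac mNn_o,\qquad T=e^{-\tau H/2}\,g\,e^{-\tau H/2}.$$
A positive affine sequence is log-concave. By Lemma 7, $T$ satisfies the hypotheses of Proposition 8. It is also self-adjoint and positive definite. By (6), every unit vector $u$ in sector $k\in\{N-1,N,N+1\}$ satisfies
$$|\langle u,gu\rangle-q_k|\le\sqrt{\xi\epsilon(u)}\le q_k\sqrt{\xi\epsilon(u)}.\tag{9}$$

Since $\sqrt{\xi\epsilon}\le\xi/(4\tau)+\tau\epsilon$, we obtain in sector $k$ the operator inequalities
$$g\le q_k\Big(1+\frac\xi{4\tau}+\tau(H-E_k)\Big)\le q_k\,e^{\xi/(4\tau)}e^{\tau(H-E_k)}.$$
Multiplying on both sides by $e^{-\tau H/2}$ yields
$$r_k\le q_k\,e^{\xi/(4\tau)}e^{-\tau E_k}.\tag{10}$$

Now let $F$ be the span of two lowest eigenvectors of $H$ in sector $N$. Unit vectors in $F$ have $\epsilon\le\Gamma$. If $u\in F$ is a unit vector, then $v=e^{-\tau H/2}u$ lies in $F$, and $\|v\|^2\ge e^{-\tau(E_N+\Gamma)}$. By (9),
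$$\langle u,Tu\rangle=\langle v,gv\rangle\ge q_N(1-\sigma)e^{-\tau(E_N+\Gamma)}.$$
Since $\dim F=2$, the min–max principle gives
$$r_N'\ge q_N(1-\sigma)e^{-\tau(E_N+\Gamma)}.\tag{11}$$

*Step 4: conclusion.* Insert (10) and (11) into $(r_N')^2\le r_{N-1}r_{N+1}$, and use $\Delta_N\ge0$:
$$q_N^2(1-\sigma)^2\exp\Big(-2\tau\Gamma-\frac{\xi}{2\tau}\Big)\le q_{N+1}q_{N-1}.$$
Choose $\tau=\frac12\sqrt{\xi/\Gamma}$, so that the exponential equals $e^{-2\sigma}$. By (7) and (8),
$$\frac{(1-\sigma)^2e^{-2\sigma}}{(1+\sigma)^2}\le1-\frac1{4N^2}.$$
The left side is at least $(1-\sigma)^6\ge1-6\sigma$. Therefore $\sigma\ge1/(24N^2)$. ∎

## 5. The Bose–Hubbard model

We prove stiffness using reflections of the graph. The argument does not use reflection positivity, and it works at every filling.

Say that an edge $xy$ has a **mirror** if there are an involutive graph automorphism $\theta$ and a partition $V=V_+\sqcup V_0\sqcup V_-$ such that:

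- $\theta$ fixes $V_0$ pointwise and exchanges $V_+$ with $V_-$;
- $x\in V_+$ and $y=\theta x$;
- every edge between $V_+$ and $V_-$ has the form $\{w,\theta w\}$.

In a complete graph, the transposition of $x$ and $y$ is a mirror. In the cycle $\mathbb Z/L$, the edge $\{1,0\}$ has the mirror $\theta j=1-j$, with $V_+=\{1,\dots,\lfloor L/2\rfloor\}$. A mirror in one factor gives a mirror in a Cartesian product. So every edge of a graph in Theorem 1 has a mirror. Apart from connectedness, this is the only property of $G$ that we use.

**Lemma 9.** Let $H$ be as in (1), and let $xy$ be an edge with a mirror. In every sector $k$ and for every real $s$,
$$H+s(n_x-n_y)\ge E_k-\frac{ks^2}{2t}.$$

*Proof.* We use the following elementary fact twice, in two different bases.

> $(*)$ Replacing every off-diagonal entry of a Hermitian matrix by minus its absolute value cannot increase its lowest eigenvalue.

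This follows by replacing a trial vector by the vector of the absolute values of its coordinates.

For $w\in V_+$, define
$$c_w=\frac{a_w+a_{\theta w}}{\sqrt2},\qquad b_w=\frac{i(a_w-a_{\theta w})}{\sqrt2},$$
and for $w\in V_0$ put $c_w=a_w$. This is a unitary change of bosonic modes. For $w\in V_+$, direct substitution gives $n_w+n_{\theta w}=c_w^*c_w+b_w^*b_w$ and
$$\begin{aligned}
X_w&:=a_w^*a_{\theta w}+a_{\theta w}^*a_w=c_w^*c_w-b_w^*b_w,\\
Y_w&:=-i(a_w^*a_{\theta w}-a_{\theta w}^*a_w)=c_w^*b_w+b_w^*c_w,\\
Z_w&:=n_w-n_{\theta w}=i(b_w^*c_w-c_w^*b_w).
\end{aligned}$$

We claim that $H$ has real nonpositive off-diagonal entries in the occupation basis of the new modes. Its terms are as follows.

- An edge $ww'$ inside $V_+$, together with its mirror image, contributes $-t(c_w^*c_{w'}+b_w^*b_{w'})$ plus the adjoint.
- An edge from $w\in V_+$ to $v\in V_0$, together with its mirror image, contributes $-\sqrt2\,t\,c_w^*c_v$ plus the adjoint.
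- An edge $\{w,\theta w\}$ contributes $-tX_w$, which is diagonal.
- Terms supported in $V_0$ are unchanged.
- The interaction at $w$ and $\theta w$ equals $\frac U4Z_w^2$ plus a function of the diagonal operator $n_w+n_{\theta w}$. The off-diagonal part of $Z_w^2$ is $-(b_w^*c_w)^2-(c_w^*b_w)^2$.

Since $U\ge0$, the claim follows.

The operator $H$ preserves the parity of the number of $b$-particles, while $Z_x$ changes it. Their nonzero entries therefore occupy different positions. The matrix of absolute values of $Z_x$ is $Y_x$. Applying $(*)$ in the new basis gives
$$E_k(H+sZ_x)\ge E_k(H-|s|Y_x).$$

Now return to the original occupation basis. The operator $H-|s|Y_x$ is $H$ with the hopping amplitudes on the edge $xy$ changed from $t$ to $t\mp i|s|$. Applying $(*)$ again gives
$$E_k(H-|s|Y_x)\ge E_k\Big(H-\big(\sqrt{t^2+s^2}-t\big)X_x\Big).$$
Finally, $X_x\le c_x^*c_x\le k$ and $\sqrt{t^2+s^2}-t\le s^2/(2t)$. ∎

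**Proof of Theorem 1.** Let $u$ be a unit vector in sector $k$. Taking expectations in Lemma 9 and optimizing over $s$ gives, for every edge $xy$,
$$|\langle u,(n_x-n_y)u\rangle|\le\sqrt{2k\epsilon(u)/t}.$$
Sum along shortest paths from $x$, average over their endpoints, and use $\sum_yn_y=k$. This gives
$$\Big|\langle u,n_xu\rangle-\frac km\Big|\le D\sqrt{2k\epsilon(u)/t}.$$
In particular, $\rho_k(x)=k/m$. Since $N+1\le2N$, condition (6) holds in sectors $N-1,N,N+1$ with $\chi=2ND^2/t$. Theorem 6 now gives the stated bound.

For the hard-core case, let $U\to\infty$ with $N<m$. The two lowest eigenvalues converge to those of the hopping operator compressed to the subspace where all $n_x\le1$. The bound does not depend on $U$, so it passes to the limit. ∎

## 6. Arbitrary convex potentials

**Proof of Theorem 2.** Fix a sector $k$, a site $x$, and all the fields except $v_x$. The ground energy $f(v_x)$ is concave, because it is a minimum of affine functions. It is smooth, because the eigenvalue is simple. By the Hellmann–Feynman theorem, $f'=\rho_k(x)\in[0,k]$. Hence
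$$\int_{\mathbb R}|f''|\le k.$$

Call $v$ *bad* if it belongs to an interval $I$ with $\int_I|f''|>\chi|I|$. By the one-dimensional Hardy–Littlewood maximal inequality, the bad set has Lebesgue measure at most $2k/\chi$. So $v_x$ is bad with conditional probability at most $2k/(\chi\delta)$.

If $v_x$ is not bad, then $|f'(v_x+s)-f'(v_x)|\le\chi|s|$ for every real $s$. Integrating gives (2) at site $x$ for the perturbed Hamiltonian.

Take a union bound over all sites and over $k=N-1,N,N+1$. The three sectors are all $\chi$-stiff except with probability at most $6mN/(\chi\delta)$. Choose $\chi=1/(1152\,m^2N^2\eta)$ and apply Theorem 6. ∎

## 7. Spin systems

**Proof of Theorem 3(a).** Rotate the spins in one part of the graph by $\pi$ about the third axis. This puts $H$ in the form (S), with $t_{xy}=j_{xy}/2$, $J_{xy}=j_{xy}$ and affine $W_x$.

The sector $S^3_{\rm tot}=0$ has particle number $N=\frac12\sum_x\kappa_x$, which is an integer. Every $SU(2)$ multiplet meets this sector. By the Lieb–Mattis theorem [LM], the ground state is a unique singlet, and the lowest state with $S^3_{\rm tot}=1$ has total spin 1. Hence the full spectral gap equals $\Gamma_N$, and $\Gamma_N\le E_{N+1}-E_N$.

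Spin reversal gives $E_{N-1}=E_{N+1}$, so Theorem 5 gives the opposite inequality. Therefore
$$\Gamma_N=E_{N+1}-E_N,\tag{12}$$
and the first excited level contains a triplet. ∎

**Proof of Theorem 3(b).** Put $m=L^d$. We use two published facts about the unrotated Hamiltonian on an even torus ([DLS, KLS]; see also [Ta, Ch. 4]).

*Gaussian domination.* For all real numbers $h_x$,
$$H-\sum_{x\sim y}(h_x+h_y)(S_x^3+S_y^3)+\frac12\sum_{x\sim y}(h_x+h_y)^2\ge E_N.$$

*Néel order.* Let $O=\sum_x(-1)^{x_1+\dots+x_d}S_x^3$. If $d\ge3$, or if $d=2$ and $S\ge1$, then the ground state satisfies $\langle O^2\rangle\ge c\,m^2$ for some $c>0$ and all large even $L$.

Take $h_x=1/m$ in the first fact, and evaluate it on the ground state of the sector $S^3_{\rm tot}=1$. There are $dm$ edges, so
$$E_{N+1}-\frac{4d}m+\frac{2d}m\ge E_N.$$
By (12), the gap is at least $2d/m$.

The upper bound is the argument of Horsch and von der Linden [HL]. The ground state is a singlet, so $\langle O\rangle=0$. Applying $O$ to the ground state therefore gives a trial state orthogonal to it, and
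$$\Gamma_N\le\frac{\langle[O,[H,O]]\rangle}{2\langle O^2\rangle}.$$
The numerator is a sum of $dm$ terms bounded independently of $L$. By Néel order, the ratio is at most a constant times $1/m$. ∎

**Proof of Theorem 4.** On block-symmetric functions,
$$\mathcal L=N(M-N)-\sum_{\{x,y\}}(S_x^+S_y^-+S_y^+S_x^-)+\sum_x(n_x^2-\kappa_xn_x).$$
The last sum accounts for swaps within a block. Drop the constant $N(M-N)$ and add either $\sum_xW_x(n_x)$ or $H$. Call the resulting operator $H_0$, and regard it as acting on all sectors. We have
$$\hat N^2=\sum_xn_x^2+2\sum_{\{x,y\}}n_xn_y.$$
Both $H_0-\hat N^2$ and $H_0+\hat N^2$ are convex Hamiltonians. Indeed, the extra unit of hopping on every pair allows $J_{xy}$ to change by $\pm2$, and the terms $n_x^2$ in $\mathcal L$ keep the on-site potentials convex.

Their charge gaps are $\Delta_N(H_0)-2$ and $\Delta_N(H_0)+2$, and both have the same $\Gamma_N$ as $H_0$. Theorem 5 applied to the first gives $\Delta_N(H_0)\ge2$. Applied to the second, it gives
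$$\Gamma_N\ge\tfrac12\big(\Delta_N(H_0)+2\big)\ge2.$$
Equality holds for $M=2$, $N=1$ and zero potential. ∎

## 8. Adiabatic computation and remaining questions

Consider a linear path of Hamiltonians with a simple ground state, gap at least $\gamma$, and derivative of norm at most $B$. By the adiabatic theorem [JRS], the ground state can be followed with error $\varepsilon$ in time $O\big(\varepsilon^{-1}(B\gamma^{-2}+B^2\gamma^{-3})\big)$.

**Corollary 10.** On the graphs of Theorem 1, take $t=1$. For every $U\ge0$ and every $N$, the Bose–Hubbard ground state can be prepared adiabatically from the product state $(\sum_xa_x^*)^N|0\rangle$, suitably normalized, in time polynomial in $m$, $N$, $U$ and $1/\varepsilon$.

*Proof.* The product state is the ground state at $U=0$. Increase the interaction linearly from $0$ to $U$. The derivative has norm at most $UN^2/2$, and Theorem 1 bounds the gap along the whole path. ∎

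Two things are not proved here. First, I do not expect the powers of $m$ and $N$ in Theorems 1 and 2 to be optimal. Second, Theorem 1 uses the quadratic form of the interaction and the existence of mirrors, both only in Lemma 9. Extending it to every site-independent convex interaction on every vertex-transitive graph remains open. By Theorem 6, it would suffice to prove (2) with polynomial $\chi$.
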